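\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}
\usepackage[top=3cm,bottom=3cm,left=2.5cm,right=2.5cm,letterpaper]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\title[Jerison's monotonicity conjecture in the plane]{Monotonicity of the First Nonconstant Neumann Eigenfunctions of Centrally Symmetric Convex Domains in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

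\begin{abstract}
We prove Jerison's monotonicity conjecture in the plane: on a bounded, centrally symmetric, convex planar domain, every first nonconstant Neumann eigenfunction is strictly increasing in some direction. Apart from the one-dimensional modes of a rectangle, the eigenfunction has exactly one hot spot and one cold spot, and is strictly monotone along both boundary arcs between them. The boundary need not be smooth and the eigenvalue need not be simple. We also prove that the hot spot of the lowest odd eigenfunction is unique on convex domains with one axis of symmetry, with the same exception.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
Let $\Omega\subset\RR^2$ be a bounded convex domain with outward unit normal $\nu$. The Neumann problem
\begin{equation*}
\begin{cases}
\Delta u+\mu u=0&\text{in }\Omega,\\
\partial_\nu u=0&\text{on }\partial\Omega
\end{cases}
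\end{equation*}
has eigenvalues $0=\mu_0<\mu_1\leq\mu_2\leq\cdots\to\infty$, where
\[
\mu_1=\min_{\substack{u\in H^1(\Omega)\setminus\{0\}\\ \int_\Omega u=0}}\frac{\int_\Omega|\nabla u|^2}{\int_\Omega u^2}.
\]
By a \emph{first eigenfunction} we mean any eigenfunction for $\mu_1$. These functions give the long-time profile of a generic temperature distribution in an insulated plate, and their maximum and minimum points are called hot and cold spots.

Rauch conjectured that these points lie on the boundary. This can fail for planar domains with holes \cite{BW99} and for convex bodies of high dimension \cite{Dio24}. It was proved for several classes of planar domains in \cite{BB99,JN00,Pas02,AB04,Miy09}, and for triangles by Judge and Mondal \cite{JM20}. In some of these cases much more is true: the eigenfunction increases in a fixed direction, so that all its level sets are graphs over one line. This holds for lip domains \cite{AB04,Roh23} and, by the work of Chen, Gui and Yao \cite{CGY26}, for triangles. Jerison and Nadirashvili \cite{JN00} proved it for convex domains with two perpendicular axes of symmetry, where they also showed that the hot spot is unique unless the domain is a rectangle. Jerison's monotonicity conjecture asserts that, for a convex domain, central symmetry alone forces a direction of monotonicity; see \cite{Jer19} and also \cite{JN00}.

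There has been decisive progress on Rauch's conjecture this year. A preprint of OpenAI \cite{Ope26} proves that first eigenfunctions of smooth simply connected planar domains have no interior critical points. Extensions to nonsmooth domains appear in \cite{Li26,DJYZ26}. For centrally symmetric convex planar domains, Deng, Jiang and Yang \cite{DJY26} showed that both extrema are attained only on the boundary. These conclusions do not limit the oscillation of the eigenfunction \emph{along} the boundary, and so they give neither a direction of monotonicity nor uniqueness of the hot spot. Indeed, Miyamoto \cite{Miy13} constructed convex planar domains with arbitrarily many isolated local maxima on the boundary.

In this paper we prove the monotonicity conjecture in the plane. We call a unit vector $e$ a \emph{normal at} $p\in\partial\Omega$ if $(z-p)\cdot e\leq0$ for all $z\in\Omega$. We call an eigenfunction a \emph{rectangular mode} if $\Omega$ is a rectangle and the eigenfunction depends only on the coordinate along one side.

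\begin{theorem}\label{thm:main}
Let $\Omega\subset\RR^2$ be a bounded convex domain with $\Omega=-\Omega$, and let $u$ be any first eigenfunction. Then there is a unit vector $e$ such that
\begin{equation}\label{eq:monotone}
\partial_eu>0\qquad\text{in }\Omega.
\end{equation}
Moreover, unless $u$ is a rectangular mode, there is a point $p\in\partial\Omega$ with the following properties.
\begin{enumerate}
\item The function $u$ is strictly increasing along both arcs of $\partial\Omega$ from $-p$ to $p$. Its only local maximum in $\overline\Omega$ is at $p$, and its only local minimum is at $-p$.
\item The inequality \eqref{eq:monotone} holds for every normal $e$ at $p$.
\item If $\partial\Omega$ is smooth with positive curvature, then $\pm p$ are the only critical points of $u$ in $\overline\Omega$, and both are nondegenerate.
\end{enumerate}
\end{theorem}

Two perpendicular axes of symmetry give a center of symmetry, so this theorem contains the result of Jerison and Nadirashvili quoted above. The proof does not use \cite{Ope26}, its extensions, or \cite{DJY26}. Since the theorem applies to every element of the eigenspace, it has the following consequence.

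\begin{corollary}\label{cor:embedding}
Let $\Omega$ be as in Theorem~\ref{thm:main} and not a square. If $u_1,u_2$ are linearly independent first eigenfunctions, then $(u_1,u_2)$ is a homeomorphism of $\overline\Omega$ onto a strictly convex body and a diffeomorphism between the interiors.
\end{corollary}

Our second result concerns domains with a single axis of symmetry. For smooth convex domains of this kind, Pascu \cite{Pas02} proved that an odd first eigenfunction attains its extrema only on the boundary. We determine its behavior along the boundary.

\begin{theorem}\label{thm:mirror}
Let $\Omega\subset\RR^2$ be a bounded convex domain symmetric about the line $\{y=0\}$, and put
\[
\Omega_+=\Omega\cap\{y>0\},\qquad \Sigma=\partial\Omega\cap\{y>0\}.
\]
Let $u$ be the lowest Neumann eigenfunction that is odd in $y$, taken positive in $\Omega_+$. Unless $u$ is a rectangular mode, there is a point $p\in\Sigma$ such that:
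\begin{enumerate}
\item $u$ is strictly increasing along $\Sigma$ from each endpoint to $p$;
\item $\partial_eu>0$ in $\Omega_+$ for every normal $e$ at $p$.
\end{enumerate}
In particular, $u$ attains its maximum over $\overline\Omega$ only at $p$.
\end{theorem}

\begin{remark}
In both theorems $u$ is odd under the symmetry (see Lemma~\ref{lem:odd}), and this matters. A thin circular sector is convex and has an axis of symmetry, but its first eigenfunction is radial \cite{LS10} and is extremal along the whole circular arc.
\end{remark}

Our starting point is the argument by which Seto, Wei and Xia \cite{SWX26} obtained a sharp lower bound for $\mu_1$ on geodesic triangles. They apply Green's identity to the eigenfunction and a second solution of the same equation whose boundary flux has a known sign. This forces the nodal set to reach each side, and plane topology then produces one nodal domain too many. We run this scheme at a boundary point where monotonicity would fail. For Theorem~\ref{thm:mirror}, their radial solution is replaced by a plane wave, which we subtract from $u$ in the manner of Miyamoto \cite{Miy09}. For Theorem~\ref{thm:main}, the two solutions are the partial derivatives of $u$. Their signs divide the boundary of the quotient of $\Omega$ by $z\mapsto-z$ into three sides. Green's formula forces a nodal domain to reach one prescribed side, and the region that it cuts off contradicts minimality. Here minimality refers to Rohleder's variational principle for $\nabla u$ \cite{Roh23}. We also use deformation of the domain and nodal sets of directional derivatives, as in \cite{JN00,JM20}.

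\subsection*{Organization of the paper}
In \S\ref{sec:prelim} we fix notation and recall what we need about convex domains and nodal sets. In \S\ref{sec:central} we prove Theorem~\ref{thm:main} and Corollary~\ref{cor:embedding}. The main step is Proposition~\ref{prop:pattern}, which rules out a sign pattern near the boundary. We apply it first to smooth domains and then, after an approximation, to general ones. In \S\ref{sec:mirror} we prove Theorem~\ref{thm:mirror}.

\section{Notation and basic facts}\label{sec:prelim}
Throughout, $\Omega$ is a bounded convex planar domain and $z=(x,y)$. The normal $\nu$ and the \emph{clockwise} unit tangent $T$ are defined almost everywhere on $\partial\Omega$. Boundary values of $H^1$ functions are traces. We call $\Omega$ an \emph{oval} if $\partial\Omega$ is $C^\infty$ with curvature $\kappa>0$. For a vector field $X=(\alpha,\beta)$ we put $\curl X=\beta_x-\alpha_y$ and
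\begin{equation}\label{eq:E}
E(X)=\int_\Omega(\dv X)^2+(\curl X)^2=\int_\Omega|\nabla X|^2+2J(\alpha,\beta),
\qquad
J(\alpha,\beta)=\int_\Omega(\alpha_x\beta_y-\alpha_y\beta_x).
\end{equation}

\subsection{Eigenfunctions of convex domains}
Neumann eigenfunctions are real analytic in $\Omega$ and belong to $H^2(\Omega)\subset C(\overline\Omega)$ \cite[Theorem~3.2.1.3]{Gri85}. On the boundary, $\nabla u=(du/ds)\,T$ almost everywhere. If $\Omega$ is an oval and $X\in H^1(\Omega;\RR^2)$ satisfies $X\cdot\nu=0$, then Green's formula gives
\begin{equation}\label{eq:gaffney}
E(X)=\int_\Omega|\nabla X|^2+\int_{\partial\Omega}\kappa|X|^2\,ds.
\end{equation}

The first Dirichlet eigenvalue satisfies $\lambda_1(\Omega)>\mu_1(\Omega)$; see \cite{Fil05}. We use the maximum principle in the following form. If $h\in H^1(\Omega)$ and $\Delta h+\mu h=0$ with $\mu<\lambda_1(\Omega)$, then
\begin{equation}\label{eq:maxprinciple}
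h\geq0\ \text{ on }\partial\Omega\quad\Longrightarrow\quad h>0\ \text{ in }\Omega\quad\text{or}\quad h\equiv0.
\end{equation}

If $\Omega$ has a center or an axis of symmetry, there are ovals $\Omega_n\supset\Omega$ with the same symmetry that converge to $\Omega$ in the Hausdorff distance. We call these \emph{approximating ovals}. They are uniformly Lipschitz, so the embeddings $H^1(\Omega_n)\subset L^4(\Omega_n)$ and $H^2(\Omega_n)\subset C^{1/2}(\overline{\Omega_n})$ hold with uniform constants. Also $\mu_j(\Omega_n)\to\mu_j(\Omega)$ for every $j$ \cite[\S2.3]{Hen06}.

The next lemma identifies the exceptional case of both theorems.

\begin{lemma}\label{lem:rectangle}
Let $u$ be a nonconstant Neumann eigenfunction. If $u$ is constant on a segment of $\partial\Omega$, or if $\partial_eu\equiv0$ for some unit vector $e$, then $u$ is a rectangular mode.
\end{lemma}

\begin{proof}
In the first case, even reflection extends $u$ analytically across the segment. The derivative of $u$ in the direction of the segment has zero Cauchy data there, so it vanishes identically. In both cases we may therefore assume $u_x\equiv0$. Then $u=c\cos(\sqrt\mu\,y+\delta)$, and the boundary condition reads $u_y\nu_y=0$. Outside finitely many horizontal lines we get $\nu_y=0$ almost everywhere, and on those lines $\nu_x=0$ almost everywhere. A convex domain with only these normals is a rectangle with sides parallel to the axes.
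\end{proof}

\subsection{Topology of nodal domains}
A \emph{nodal domain} of $h$ is a component of $\{h\neq0\}\cap\Omega$. Suppose that $h\in H^1(\Omega)$ is locally Lipschitz in $\Omega$ and that $G$ is a union of nodal domains. Then $h\one_G$ is locally Lipschitz with gradient $\one_G\nabla h$, so $h\one_G\in H^1(\Omega)$. We also use the fact that two paths in a closed topological disk must meet if their endpoints interlace on the boundary.

The following lemma is well known; compare \cite{BB99,Kla09}.

\begin{lemma}\label{lem:odd}
If $\Omega=-\Omega$, then every first eigenfunction is odd, and $\mu_1$ has multiplicity at most two.
\end{lemma}

\begin{proof}
Let $u$ be a first eigenfunction. By Courant's theorem, $\{u>0\}$ and $\{u<0\}$ are connected. By \eqref{eq:maxprinciple}, there are $z,z'\in\partial\Omega$ with $u(z)>0>u(z')$. If $u$ were even, we could join $z$ to $-z$ in $\{u>0\}$ and $z'$ to $-z'$ in $\{u<0\}$, and the two paths would meet. Hence the even part of every first eigenfunction is zero.

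If the multiplicity were at least three, some first eigenfunction would satisfy $u(0)=0$ and $\nabla u(0)=0$. Its leading Taylor term is harmonic, so there are four segments issuing from $0$ on which the sign of $u$ alternates. The two positive segments can be closed up to a Jordan curve in $\{u>0\}\cup\{0\}$. This curve disconnects $\{u<0\}$, a contradiction.
\end{proof}

\section{Monotonicity on centrally symmetric domains}\label{sec:central}
In this section $\Omega=-\Omega$.

\subsection{The variational problem for the gradient}
Let
\[
\cX=\{X\in H^1(\Omega;\RR^2):\ X(-z)=X(z),\ \ X\cdot\nu=0\text{ on }\partial\Omega\}.
\]
On the boundary we write $X=fT$. Since $T(-z)=-T(z)$, the function $f$ is odd.

To reach every eigenfunction of a double eigenvalue, we shall have to perturb the energy $E$. A \emph{perturbation} is a quadratic form
\[
R(X)=\int_\Omega A\nabla\alpha\cdot\nabla\alpha+A\nabla\beta\cdot\nabla\beta+W|X|^2,\qquad X=(\alpha,\beta),
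\]
where the symmetric matrix function $A$ and the scalar function $W$ are smooth, even and compactly supported in $\Omega$. This expression keeps its form under orthogonal changes of coordinates. We call $R$ \emph{admissible} if $\|A\|\leq\frac12$ everywhere. We always assume that either $\Omega$ is an oval and $R$ is admissible, or $\Omega$ is arbitrary and $R=0$. Put
\[
\Lambda=\inf_{X\in\cX\setminus\{0\}}\frac{E(X)+R(X)}{\int_\Omega|X|^2},
\]
and call a minimizer a \emph{ground field}.

Odd test fields contribute nothing to the first variation at an even field. Hence every component $h=X\cdot e$ of a ground field is a smooth solution of
\begin{equation}\label{eq:component}
\dv\bigl((I+A)\nabla h\bigr)+(\Lambda-W)h=0\qquad\text{in }\Omega.
\end{equation}
On an oval, \eqref{eq:gaffney} shows that ground fields exist and, together with zero, form a finite-dimensional space. Near $\partial\Omega$ they solve $\Delta X+\Lambda X=0$ with
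\begin{equation}\label{eq:bc}
X\cdot\nu=0,\qquad\curl X=0\qquad\text{on }\partial\Omega.
\end{equation}
These are the absolute boundary conditions for the Hodge Laplacian. They are elliptic, so ground fields on an oval are smooth up to the boundary \cite[Chapter~5, \S9]{Tay11}.

The unperturbed problem is described by Rohleder's principle \cite{Roh23}. We include its short proof.

\begin{lemma}\label{lem:rohleder}
If $R=0$, then $\Lambda=\mu_1$, and the ground fields are exactly the gradients of first eigenfunctions.
\end{lemma}

\begin{proof}
Given $X\in\cX$, solve $\Delta\varphi=\dv X$ with the Neumann condition and $\Delta\psi=\curl X$ with the Dirichlet condition. Put $\nabla^\perp\psi=(-\psi_y,\psi_x)$. Both $X-\nabla\varphi$ and $\nabla^\perp\psi$ are orthogonal in $L^2$ to all gradients. Their difference is curl free, hence a gradient, hence zero. Expanding in eigenfunctions gives
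\[
E(X)=\int_\Omega(\Delta\varphi)^2+(\Delta\psi)^2\geq\mu_1\int_\Omega|\nabla\varphi|^2+\lambda_1\int_\Omega|\nabla\psi|^2\geq\mu_1\int_\Omega|X|^2.
\]
For $X\neq0$, equality holds exactly when $\psi=0$ and $\varphi$ is a first eigenfunction up to a constant. Gradients of first eigenfunctions belong to $\cX$ by Lemma~\ref{lem:odd}.
\end{proof}

The next lemma takes the place of Courant's theorem. It restricts the ways in which a ground field can be cut along the nodal sets of its components.

\begin{lemma}[Splitting]\label{lem:split}
Let $X=(\alpha,\beta)$ be a ground field, written in any Cartesian coordinates. Let $G=-G$ and $H=-H$ be possibly empty unions of nodal domains of $\alpha$ and $\beta$ respectively, and assume that $\alpha$ has one sign on $G$. Put
\[
X'=(\alpha\one_G,\ \beta\one_H).
\]
Suppose that at almost every point of $\partial\Omega$ either $X'=0$ or $X'=X$. Then $G=\varnothing$ or $G=\Omega$.
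\end{lemma}

\begin{proof}
We first show that for $a,b\in H^1(\Omega)$,
\begin{equation}\label{eq:jacobian}
ab=0\ \text{ a.e.\ on }\partial\Omega\quad\Longrightarrow\quad J(a,b)=0.
\end{equation}
By Green's formula, $J$ vanishes when one of its arguments lies in $H_0^1(\Omega)$. Thus $J(a,b)$ depends only on the traces of $a$ and $b$. The functions
\[
\tilde a=\operatorname{sgn}(a)\max\{|a|-|b|,0\},\qquad \tilde b=\operatorname{sgn}(b)\max\{|b|-|a|,0\}
\]
are Lipschitz functions of $(a,b)$ and have the same traces as $a$ and $b$. Since $\tilde a\tilde b=0$ in $\Omega$, at almost every point one of their gradients vanishes. Hence $J(a,b)=J(\tilde a,\tilde b)=0$.

Now write $X'=(\alpha',\beta')$ and $X''=X-X'=(\alpha'',\beta'')$. By hypothesis both fields lie in $\cX$, and $\alpha'\beta''=\alpha''\beta'=0$ on $\partial\Omega$. Consider the nonnegative form
\[
Q(Y)=E(Y)+R(Y)-\Lambda\int_\Omega|Y|^2,\qquad Y\in\cX.
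\]
The functions $\alpha'$ and $\alpha''$ live on disjoint sets, as do $\beta'$ and $\beta''$. By \eqref{eq:E} and \eqref{eq:jacobian},
\[
0=Q(X)=Q(X')+Q(X'')+2J(\alpha',\beta'')+2J(\alpha'',\beta')=Q(X')+Q(X'').
\]
Therefore $X'$ is zero or a ground field. In either case $\alpha\one_G$ is a solution of \eqref{eq:component} that does not change sign. By the strong maximum principle it vanishes everywhere or nowhere.
\end{proof}

\subsection{A forbidden sign pattern}
We say that $X\in\cX$ \emph{peaks at} $p\in\partial\Omega$ if $f\geq0$ almost everywhere on the clockwise arc from $-p$ to $p$. Since $f$ is odd, this means that $X$ points towards $p$ along both arcs. If $e$ is a normal at $p$, then $z\cdot e$ is nondecreasing along both arcs from $-p$ to $p$. Consequently,
\begin{equation}\label{eq:peak}
X\text{ peaks at }p\quad\Longrightarrow\quad X\cdot e\geq0\ \text{ on }\partial\Omega\ \text{ for every normal $e$ at $p$}.
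\end{equation}

\begin{proposition}\label{prop:pattern}
Let $X$ be a ground field that peaks at $p$, and let $e$ be a normal at $p$. Let $q\in\partial\Omega$ have a unique normal $\nu(q)$, with $\nu(q)\cdot e>0$. Choose coordinates in which $\nu(q)=(0,1)$, and write $X=(\alpha,\beta)$. Then there are no open segments $\ell_-,\ell_+\subset\Omega$, ending at points $q_-,q_+\in\partial\Omega$, such that
\[
\alpha<0\ \text{ on }\ell_-,\qquad\alpha>0\ \text{ on }\ell_+,
\]
and one of the following holds:
\begin{enumerate}[\upshape(a)]
\item $q_-=q_+=q$, and $\ell_-$ lies to the left and $\ell_+$ to the right of the vertical line through $q$;
\item the clockwise arc from $q_-$ to $q_+$ has $q$ in its interior, and $X=0$ almost everywhere on it.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that such segments exist. Reflection in the $y$-axis reverses the sign of $\alpha$ and exchanges left and right, so it preserves the hypotheses. We may thus assume that $p$ lies on the closed clockwise arc from $q$ to $-q$.

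\medskip\noindent\emph{Step 1: The three sides.}
Along this arc,
\[
\nu=(\sin\omega,\cos\omega),\qquad T=(\cos\omega,-\sin\omega),\qquad (\alpha,\beta)=(f\cos\omega,-f\sin\omega),
\]
where $\omega\in[0,\pi]$ is nondecreasing. Since $\nu(q)\cdot e>0$, we have $\omega<\pi/2$ between $q$ and $p$. Choose a point $m$ of the arc, not preceding $p$, such that $\omega\leq\pi/2$ before $m$ and $\omega\geq\pi/2$ after $m$. We have $f\geq0$ before $p$ and $f\leq0$ after $p$. This gives the following signs almost everywhere:
\begin{equation}\label{eq:table}
\begin{array}{l|c|c}
\text{side}&\alpha&\beta\\ \hline
S_1:\ \text{from $q$ to $p$}&\geq0&\leq0\\
S_2:\ \text{from $p$ to $m$}&\leq0&\geq0\\
S_3:\ \text{from $m$ to $-q$}&\geq0&\geq0
\end{array}
\end{equation}
Some sides may be empty. Since $X$ is even, the signs on $-S_j$ are the same as on $S_j$.

\medskip\noindent\emph{Step 2: The negative nodal domain reaches $\pm S_2$.}
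Let $N$ be the nodal domain of $\alpha$ containing $\ell_-$. The set $N\cup(-N)$ is neither empty nor all of $\Omega$. Lemma~\ref{lem:split}, applied with $G=N\cup(-N)$ and $H=\varnothing$, therefore shows that the trace of $\alpha\one_N$ is negative on a set of positive measure. Since $\alpha\one_N\geq\min\{\alpha,0\}$, the trace of $\alpha$ is also negative there. By \eqref{eq:table}, almost every point of this set is interior to $\pm S_2$. In case (b), almost every such point also lies outside the closed arc from $q_-$ to $q_+$ and outside the opposite arc.

The trace of an $H^1$ function is its limit along almost every ray from the origin. Hence we can choose a point $z$ with the properties just listed such that $tz\in N$ for all $t<1$ close to $1$. It follows that there is a polygonal path from $q_-$ to $z$ that starts along $\ell_-$ and lies in $N$ except for its endpoints.

\medskip\noindent\emph{Step 3: The region cut off by this path.}
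Let $\Pi$ be the complex squaring map. It identifies opposite points and maps $\overline\Omega$ onto a closed topological disk. The even function $\alpha$ descends to this disk. After erasing loops from the image of our path, we obtain a simple crosscut $\gamma$ of $\Pi(\Omega)$ from $\Pi(q_-)$ to $\Pi(z)$. It starts along $\Pi(\ell_-)$, and $\alpha<0$ on it.

Replacing $z$ by $-z$ does not change $\Pi(z)$, so assume $z\in S_2$. Let $C$ be the open clockwise arc from $q_-$ to $z$. By the choice of $z$, it is less than half of $\partial\Omega$. It consists of the arc from $q_-$ to $q$, the side $S_1$, and part of $S_2$. Let $D\subset\Omega$ be the preimage of the component of $\Pi(\Omega)\setminus\gamma$ that borders $\Pi(C)$.

Then $D=-D$ is open and $\alpha<0$ on $\Omega\cap\partial D$. Hence
\[
G=D\cap\{\alpha>0\}
\]
is a symmetric union of nodal domains of $\alpha$, and $G\neq\Omega$. The points of $\ell_+$ near $q_+$ belong to $D$. In case (a) this is because they lie between $\ell_-$ and $C$, and in case (b) it is because $q_+\in C$. Thus $G\neq\varnothing$.

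\medskip\noindent\emph{Step 4: The contradiction.}
The trace of $\alpha\one_G$ is $\max\{\alpha,0\}$ on $\pm C$ and zero elsewhere. In case (b) we know that $X=0$ between $q_-$ and $q$. By \eqref{eq:table}, this trace therefore equals $\alpha$ on $\pm S_1$ and vanishes elsewhere.

Let $H=\{\beta<0\}$. By \eqref{eq:table} again, the trace of $\beta\one_H=\min\{\beta,0\}$ equals $\beta$ on $\pm S_1$ and vanishes elsewhere. Hence
\[
(\alpha\one_G,\beta\one_H)=
\begin{cases}
X&\text{on }S_1\cup(-S_1),\\
0&\text{on the rest of }\partial\Omega.
\end{cases}
\]
Since $\varnothing\neq G\neq\Omega$, this contradicts Lemma~\ref{lem:split}.
\end{proof}

\subsection{A deformation argument for ovals}
Call a ground field \emph{monotone} if $X\cdot e\geq0$ in $\Omega$ for some unit vector $e$. This condition is preserved under limits. The next lemma shows that on ovals it is also an open condition.

\begin{lemma}\label{lem:open}
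Let $\Omega$ be an oval, let $R$ be admissible, and let $X$ be a ground field.
\begin{enumerate}
\item If $X\cdot e\geq0$ in $\Omega$ for a unit vector $e$, then $X\cdot e>0$ in $\Omega$, and $X$ peaks at the point $p$ with $\nu(p)=e$. The zeros of $f$ are exactly $\pm p$, and they are simple.
\item If $f$ has exactly two zeros, then $X$ is monotone.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $X\cdot e\equiv0$, and take coordinates with $e=(0,1)$, so that $X=(\alpha,0)$. As $T\cdot e$ vanishes only at $\pm p$, we get $X=0$ on $\partial\Omega$. Apply Lemma~\ref{lem:split} to $G=\{\alpha>0\}$ and to $G=\{\alpha<0\}$, with $H=\varnothing$. It shows that $\alpha$ has no zero in $\Omega$. Hopf's lemma then gives $\alpha_y(p)\neq0$, contrary to $\curl X(p)=0$. Hence $X\cdot e>0$ in $\Omega$ by the strong maximum principle. Since $f\,T\cdot e\geq0$, the field peaks at $p$.

We claim that every zero of $f$ is simple. Suppose that $f(q)=f'(q)=0$. Choose axes with $\nu(q)=(0,1)$, and measure $x$ and $y$ from $q$. Near $q$ the boundary is a graph
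\[
y=g(x)=-\tfrac12\kappa x^2+O(x^3),\qquad\kappa=\kappa(q)>0.
\]
On this graph $\alpha=O(x^2)$ and $\beta=g'\alpha=O(x^3)$. Differentiating along it, we find at $q$ that
\[
\alpha=\beta=\alpha_x=\beta_x=0,\qquad\beta_{xx}=\kappa\beta_y.
\]
By \eqref{eq:bc}, $\alpha_y=\beta_x$ along the graph. Together with the equation $\Delta\alpha=-\Lambda\alpha$, this gives at $q$
\[
\alpha_y=0,\qquad\alpha_{xy}=\beta_{xx}=\kappa\beta_y,\qquad\alpha_{xx}+\alpha_{yy}=0.
\]
Taylor's formula now yields
\begin{equation}\label{eq:taylor}
\alpha\bigl(q+(\pm t,-t)\bigr)=\mp\kappa\,\beta_y(q)\,t^2+O(t^3),\qquad t\downarrow0.
\end{equation}
Hopf's lemma for the positive solution $X\cdot e$ gives
\[
0>\partial_y(X\cdot e)(q)=\bigl(\nu(q)\cdot e\bigr)\beta_y(q).
\]
In particular $\nu(q)\cdot e\neq0$. The point $-q$ is also a multiple zero of $f$, so we may assume that $\nu(q)\cdot e>0$. Then $\beta_y(q)<0$, and \eqref{eq:taylor} produces the configuration excluded by Proposition~\ref{prop:pattern}(a). This proves the claim.

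Thus $f$ changes sign at each of its zeros. Since $X$ peaks at $p$, the zeros are exactly $\pm p$.

(2) Since $f$ is odd, its two zeros are opposite points and $X$ peaks at one of them, say $p$. By \eqref{eq:peak}, the function $h=X\cdot\nu(p)$ is nonnegative on $\partial\Omega$, and it is positive away from $\pm p$. Take coordinates in which $\alpha=h$, and apply Lemma~\ref{lem:split} with $G=\{h<0\}$ and $H=\varnothing$. As $G\neq\Omega$, we get $G=\varnothing$.
\end{proof}

\begin{proposition}\label{prop:oval}
If $\Omega$ is an oval and $R$ is admissible, then every ground field is monotone.
\end{proposition}

\begin{proof}
Let $B\supset\Omega$ be a disk centered at the origin. For $0\leq t\leq1$ consider
\[
\Omega_t=(1-t)B+t\Omega,\qquad R_t=tR.
\]
Each Minkowski combination $\Omega_t$ is a centrally symmetric oval containing $\Omega$, and $R_t$ is admissible on it. Choose odd diffeomorphisms $\overline B\to\overline{\Omega_t}$ depending smoothly on $t$. Pushing vector fields forward identifies $\cX(\Omega_t)$ with $\cX(B)$. The resulting quadratic forms have coefficients smooth in $t$. By \eqref{eq:gaffney}, they are uniformly coercive after adding a fixed multiple of the squared $L^2$ norm. Hence the lowest eigenvalue is continuous in $t$. Together with elliptic estimates, this shows that
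\[
\mathcal G=\{(t,X):\ X\text{ is an $L^2$-normalized ground field for }(\Omega_t,R_t)\}
\]
is compact in $[0,1]\times C^1(\overline B;\RR^2)$.

Let $\mathcal M\subset\mathcal G$ consist of the pairs with $X$ monotone. It is closed. It is also open in $\mathcal G$ by Lemma~\ref{lem:open}, because a function on the circle that is $C^1$-close to one with exactly two zeros, both simple, has exactly two zeros.

Each fiber of $\mathcal G$ over $[0,1]$ is the unit sphere of a finite-dimensional space. It is therefore connected or a pair $\{X,-X\}$. Since $\mathcal M$ is invariant under $X\mapsto-X$, each fiber lies in $\mathcal M$ or in its complement. The projections of $\mathcal M$ and $\mathcal G\setminus\mathcal M$ are thus disjoint compact sets covering $[0,1]$, and one of them is empty.

For $t=0$, Lemma~\ref{lem:rohleder} shows that the ground fields are the gradients of the first eigenfunctions of the disk. Their boundary values are multiples of $\sin(\theta-\theta_0)\,T$, so they are monotone by Lemma~\ref{lem:open}(2). Hence $\mathcal M=\mathcal G$.
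\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Now let $\Omega=-\Omega$ be any bounded convex domain. Write $\mu=\mu_1(\Omega)$, and let $\cE$ be the linear span of the gradients of first eigenfunctions, with the $L^2$ inner product. Put $d=\dim\cE\leq2$. We normalize $u$ so that $\nabla u$ is a unit vector of $\cE$.

\subsubsection{Selecting the eigenfunction}
If $d=2$, approximating the domain need not produce the given eigenfunction $u$. The perturbation $R$ removes this difficulty.

\begin{lemma}\label{lem:select}
If $\Omega$ is not a square, there is a perturbation $R$ whose only minimizers on the unit sphere of $\cE$ are $\pm\nabla u$.
\end{lemma}

\begin{proof}
If $d=1$, take $R=0$. Let $d=2$. It suffices to show that the restrictions of perturbations to $\cE$, together with the inner product, span all symmetric bilinear forms on $\cE$. If they do not, they are all orthogonal to some nonzero traceless symmetric matrix. In a suitable orthonormal basis $X_1=\nabla u_1$, $X_2=\nabla u_2$, this matrix is off-diagonal. Hence $R(X_1,X_2)=0$ for every perturbation $R$. Since $A$ and $W$ are arbitrary even test functions and the products below are even, we obtain in $\Omega$
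\begin{equation}\label{eq:orthogonal}
X_1\cdot X_2=0,\qquad\partial_iX_1\cdot\partial_jX_2+\partial_jX_1\cdot\partial_iX_2=0\quad(i,j=1,2).
\end{equation}
On a small disk where $X_1\neq0$, the first identity allows us to write
\[
X_1=\rho(\cos\theta,\sin\theta),\qquad X_2=b\rho(-\sin\theta,\cos\theta),
\]
with $\rho>0$, $\theta$ and $b$ real analytic. The second identity becomes
\[
\rho^2\,(\partial_i\theta\,\partial_jb+\partial_j\theta\,\partial_ib)=0.
\]
So at each point $\nabla\theta=0$ or $\nabla b=0$. By analyticity, $\theta$ or $b$ is constant on the disk.

If $b$ is constant, then $\nabla u_2=b\nabla^\perp u_1$ is divergence free there, so $u_2\equiv0$, which is false. If $\theta$ is constant, a directional derivative of $u_1$ vanishes identically, and $\Omega$ is a rectangle by Lemma~\ref{lem:rectangle}. A rectangle with $d=2$ is a square.
\end{proof}

\subsubsection{Passing to the limit}
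\begin{lemma}\label{lem:limit}
The field $\nabla u$ peaks at some point $p\in\partial\Omega$.
\end{lemma}

\begin{proof}
On the square $(-\frac\pi2,\frac\pi2)^2$ we have $u=c_1\sin x+c_2\sin y$, and $\nabla u$ peaks at a corner. So assume that $\Omega$ is not a square, and take $R$ from Lemma~\ref{lem:select}. Let $\Omega_n$ be approximating ovals, and denote the energy \eqref{eq:E} on $\Omega_n$ by $E_n$. We pass to subsequences without comment. By the uniform $L^4$ bound, a sequence bounded in $H^1(\Omega_n)$ has vanishing $L^2$ mass on $\Omega_n\setminus\Omega$ in the limit.

Take orthonormal eigenfunctions for $\mu_1(\Omega_n),\dots,\mu_d(\Omega_n)$, each either even or odd. They are bounded in $H^2(\Omega_n)$ by \eqref{eq:gaffney}, so they converge in $H^1(\Omega)$ and smoothly on compact subsets of $\Omega$. The limits are orthonormal, have mean zero, and have Rayleigh quotient $\mu$. They therefore form a basis of first eigenfunctions of $\Omega$. By Lemma~\ref{lem:odd}, the approximating eigenfunctions are odd for large $n$. Linear combinations of their gradients give $L^2$-normalized fields $Y_n\in\cX(\Omega_n)$ with
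\[
E_n(Y_n)\leq\mu_d(\Omega_n),\qquad R(Y_n)\to R(\nabla u).
\]

Choose $\varepsilon_n>0$ with $\varepsilon_n\to0$ and $\mu_d(\Omega_n)-\mu_1(\Omega_n)=o(\varepsilon_n)$. For large $n$ the perturbation $\varepsilon_nR$ is admissible. Let $X_n$ be an $L^2$-normalized ground field for $(\Omega_n,\varepsilon_nR)$. By Lemma~\ref{lem:rohleder} and minimality,
\[
\mu_1(\Omega_n)+\varepsilon_nR(X_n)\leq E_n(X_n)+\varepsilon_nR(X_n)\leq\mu_d(\Omega_n)+\varepsilon_nR(Y_n).
\]
By \eqref{eq:gaffney}, $|R(X_n)|$ is at most a constant times $E_n(X_n)+1$. We conclude that
\begin{equation}\label{eq:limits}
E_n(X_n)\to\mu,\qquad\limsup_{n\to\infty}R(X_n)\leq R(\nabla u).
\end{equation}
Thus $X_n$ is bounded in $H^1(\Omega_n)$. It converges weakly in $H^1(\Omega)$ to an even field $X$ of unit $L^2$ norm. Interior estimates for \eqref{eq:component} make the convergence smooth on compact subsets. For $\varphi\in C_c^\infty(\RR^2)$ we have
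\[
\int_{\partial\Omega_n}\varphi\,X_n\cdot\nu\,ds=\int_{\Omega_n}\dv(\varphi X_n),\qquad
\int_{\partial\Omega_n}\varphi\,X_n\cdot T\,ds=-\int_{\Omega_n}\curl(\varphi X_n).
\]
Hence both boundary integrals converge to the corresponding integrals for $X$ on $\partial\Omega$.

The first of these limits shows that $X\in\cX$. Since $E(X)\leq\mu$, Lemma~\ref{lem:rohleder} gives $X\in\cE$. By \eqref{eq:limits} we have $R(X)\leq R(\nabla u)$, so $X=\pm\nabla u$. After changing the sign of $X_n$ if necessary, $X=\nabla u$.

By Proposition~\ref{prop:oval} and Lemma~\ref{lem:open}(1), $X_n$ peaks at a point $p_n$. We may assume that $p_n\to p\in\partial\Omega$. The open clockwise arc from $-p$ to $p$ is the part of $\partial\Omega$ in an open half-plane bounded by the line through $\pm p$. If $\varphi\geq0$ has compact support in this half-plane, then $\int_{\partial\Omega_n}\varphi\,X_n\cdot T\,ds\geq0$ for large $n$. Letting $n\to\infty$ shows that $\nabla u$ peaks at $p$.
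\end{proof}

If $u$ is a rectangular mode, then in suitable coordinates $u=c\sin(\pi y/L)$ with $c>0$ and $|y|<L/2$, and \eqref{eq:monotone} is clear. Assume from now on that it is not. Let $e$ be any normal at $p$. By \eqref{eq:peak}, $\partial_eu\geq0$ on $\partial\Omega$. By \eqref{eq:maxprinciple} and Lemma~\ref{lem:rectangle},
\[
\partial_eu>0\qquad\text{in }\Omega.
\]
This proves \eqref{eq:monotone} and part (2).

\subsubsection{Strictness and rigidity}
By Lemma~\ref{lem:limit}, $u$ is nondecreasing along both arcs from $-p$ to $p$. For part (1) it remains to show that $u$ is not constant on any arc. We use the following theorem of Caffarelli \cite{Caf77}.
\begin{quote}
Let $v\geq0$ solve $\Delta v=g\one_{\{v>0\}}$ in a disk, where $g$ is positive and $C^1$. Suppose that $\{v=0\}$ has positive Lebesgue density at a point of $\partial\{v>0\}$. Then near that point $\partial\{v>0\}$ is $C^1$, and the second derivatives of $v$ in $\{v>0\}$ extend continuously to it.
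\end{quote}

Suppose that $u=c$ on an open arc $\Gamma\subset\partial\Omega$. Then $\nabla u=0$ almost everywhere on $\Gamma$. By Lemma~\ref{lem:rectangle}, $\Gamma$ contains no segment. So there is a point $q\in\Gamma$ with a unique normal such that $\nu(q)\cdot e\neq0$. Replacing $\Gamma$ by $-\Gamma$ if necessary, we have $\nu(q)\cdot e>0$.

In a small disk about $q$ put $v=(c-u)\one_\Omega$. This function lies in $H^2$, since $c-u$ and its gradient have zero trace on $\Gamma$. A ray in the direction $e$ from a point of $\Omega$ near $q$ leaves $\Omega$ through $\Gamma$. As $\partial_eu>0$, we get $v>0$ at such points. Therefore
\[
\Delta v=\mu(c-v)\one_{\{v>0\}}.
\]
The right side is bounded, so $v\in C^1$. If $c\leq0$, then $v$ is nonnegative and superharmonic and has interior zeros, which forces $v\equiv0$. Hence $c>0$.

By convexity, $\{v=0\}$ contains a half-disk centered at $q$, so Caffarelli's theorem applies. Since $\nabla v=0$ along $\Gamma$, it gives $\nabla^2v=\mu c\,\nu\otimes\nu$ on $\Gamma$ near $q$. For $z\in\Gamma$ near $q$ it follows that
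\[
\nabla u\bigl(z-t\nu(z)\bigr)=\mu c\,t\,\nu(z)+o(t),\qquad t\downarrow0.
\]
Choose coordinates with $\nu(q)=(0,1)$, and take $q_-,q_+\in\Gamma$ just to the left and to the right of $q$. Because $\Gamma$ contains no segment, $\nu_x(q_-)<0<\nu_x(q_+)$. Thus $u_x<0$ on a short inner normal segment at $q_-$, and $u_x>0$ on one at $q_+$. This contradicts Proposition~\ref{prop:pattern}(b).

So $u$ is strictly increasing along both arcs. It has no interior local extremum by \eqref{eq:monotone}, and part (1) follows.

Finally, let $\Omega$ be an oval. By Lemma~\ref{lem:open}(1), the only critical points of $u$ are $\pm p$. Take coordinates with $\nu(p)=(0,1)$. Then $u_{xx}(p)<0$, because $du/ds$ has a simple zero at the maximum point $p$. Differentiating the boundary condition gives $u_{xy}(p)=0$, and Hopf's lemma for $u_y$ gives $u_{yy}(p)<0$. Since $u$ is odd, this proves part (3). \qed

\subsection{Proof of Corollary~\ref{cor:embedding}}
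The eigenvalue is double and $\Omega$ is not a square, so $\Omega$ is not a rectangle. Thus parts (1) and (2) of Theorem~\ref{thm:main} apply to every nontrivial combination of $u_1$ and $u_2$. Put $U=(u_1,u_2)$.

By part (1), at most two points of $\partial\Omega$ are mapped by $U$ into any given line. In particular $U$ is injective on $\partial\Omega$, since two points with the same image and any third point would be mapped into one line. So $U(\partial\Omega)$ is a Jordan curve meeting each line at most twice, and it bounds a strictly convex domain $K$.

No nontrivial combination has an interior critical point, so the Jacobian of $U$ has one strict sign in $\Omega$. By degree theory, each point of $K$ has exactly one preimage, and points outside $\overline K$ have none. Since $U(\Omega)$ is open, it equals $K$. Hence $U:\overline\Omega\to\overline K$ is a continuous bijection and is a diffeomorphism in the interior. \qed

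\section{Hot spots for domains with one axis of symmetry}\label{sec:mirror}
We now use the notation of Theorem~\ref{thm:mirror}. Let $k^2$ be the eigenvalue of $u$, with $k>0$, and let $L=\overline\Omega\cap\{y=0\}$. Then
\begin{equation}\label{eq:mixed}
\int_{\Omega_+}|\nabla\varphi|^2\geq k^2\int_{\Omega_+}\varphi^2\qquad\text{for all }\varphi\in H^1(\Omega_+)\text{ with }\varphi=0\text{ on }L,
\end{equation}
with equality only for multiples of $u$. The function $u$ does not vanish identically on $\Sigma$. Otherwise its extension by zero would be an analytic solution in the upper half-plane with bounded support. It follows that $k^2<\lambda_1(\Omega_+)$.

By symmetry and convexity, $\Omega_+$ lies in the vertical half-strip over $L$, and every normal at a point of $\Sigma$ has nonnegative $y$-component.

The main point is that $u|_\Sigma$ has no local minimum at a regular point.

\begin{proposition}\label{prop:nomin}
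There is no point $q\in\Sigma$ with all of the following properties:
\begin{enumerate}[\upshape(i)]
\item $\Omega$ contains a disk whose boundary passes through $q$, and the tangent line at $q$ meets $\overline\Omega$ only at $q$;
\item $u$ is differentiable at $q$ with $\nabla u(q)=0$;
\item $u\geq u(q)$ on $\Sigma$ near $q$.
\end{enumerate}
\end{proposition}

\subsection{Construction of the comparison function}
Suppose that $q$ is such a point. By Hopf's lemma $u(q)>0$, and we normalize $u(q)=1$. After a reflection in the $y$-axis we may assume that $\nu_x(q)\geq0$. Let $b$ and $a$ be the left and right endpoints of $L$. Define
\[
r(z)=(q-z)\cdot\nu(q)\geq0,\qquad V=\cos(kr).
\]
Then $\Delta V+k^2V=0$, and
\begin{equation}\label{eq:flux}
\partial_\nu V=k\sin(kr)\;\nu\cdot\nu(q)\qquad\text{on }\Sigma.
\end{equation}

Along $\Sigma$ from $b$ to $a$, the normal turns clockwise within the closed upper half-circle. Hence there is a point $m$ preceding $q$, possibly equal to $b$, such that
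\begin{equation}\label{eq:fluxsign}
\nu\cdot\nu(q)\leq0\ \text{ between $b$ and $m$},\qquad\nu\cdot\nu(q)\geq0\ \text{ between $m$ and $a$}.
\end{equation}
Let $K$ be the union of the closed arc from $b$ to $m$ and the convex set $\overline{\Omega_+}\cap\{kr\geq\pi/2\}$. Both components of $\nu(q)$ are nonnegative, so the maximum of $r$ over $\overline{\Omega_+}$ is attained at $b$. Thus $K$ is path connected and contains $b$. It does not contain $q$.

Define a continuous function on $\overline{\Omega_+}$ by
\[
w=\begin{cases}u-V&\text{where }kr<\pi/2,\\ u&\text{where }kr\geq\pi/2.\end{cases}
\]
In the next lemma, the sets $\{w>0\}$ and $\{w<0\}$ are taken in $\overline{\Omega_+}$.

\begin{lemma}\label{lem:green}
Every component of $\{w>0\}$ meets $K$. Every component of $\{w<0\}$ contains a point of $\partial\Omega_+\setminus K$.
\end{lemma}

\begin{proof}
Suppose that a component $G$ violates one of these statements, and put $\varphi=w\one_G$.

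If $w>0$ on $G$, then $G\cap K=\varnothing$. So $kr<\pi/2$ on $G$, and $G$ meets $\Sigma$ only between $m$ and $a$. It does not meet $L$, where $w\leq0$.

If $w<0$ on $G$, then again $kr<\pi/2$ on $G$, because $w=u\geq0$ elsewhere. In this case $G$ meets $\partial\Omega_+$ only in the closed arc from $b$ to $m$.

In both cases $\varphi=(u-V)\one_G$ has zero trace on $L$. Moreover $\varphi\,\partial_\nu V\geq0$ on $\Sigma$ by \eqref{eq:flux} and \eqref{eq:fluxsign}. Green's identity gives
\[
\int_{\Omega_+}\bigl(|\nabla\varphi|^2-k^2\varphi^2\bigr)
=\int_{\Omega_+}\bigl(\nabla\varphi\cdot\nabla(u-V)-k^2\varphi\,(u-V)\bigr)
=-\int_\Sigma\varphi\,\partial_\nu V\,ds\leq0.
\]
By \eqref{eq:mixed}, $\varphi$ is a nonzero multiple of $u$. This is impossible, since $\varphi(q)=0$ and $u(q)=1$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:nomin}}
By (i) and (iii), there is a short closed arc $\Gamma\subset\Sigma\setminus K$ with $q$ in its interior such that $w>0$ on $\Gamma\setminus\{q\}$. Let $z_1,z_2$ be its endpoints. By Lemma~\ref{lem:green}, each $z_j$ can be joined to $b$ by a path
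\[
\gamma_j\subset\{w>0\}\cup K.
\]
Neither path passes through $q$.

Near $q$ the function $w$ is a nontrivial solution of $\Delta w+k^2w=0$, with $w(q)=0$ and $\nabla w(q)=0$. By Hopf's lemma it cannot be nonnegative in any neighborhood of $q$. Choose $z_0\in\Omega_+$ with $w(z_0)<0$, so close to $q$ that the segment from $q$ to $z_0$ misses $\gamma_1\cup\gamma_2$.

By Lemma~\ref{lem:green}, we can continue this segment inside $\Omega_+\cap\{w<0\}$ to a point $z'\in\partial\Omega_+\setminus K$ with $w(z')<0$. Since $w\geq0$ on $K\cap\Omega_+$, the resulting path from $q$ to $z'$ misses both $\gamma_1$ and $\gamma_2$.

On the other hand, $z'\notin\Gamma$ and $z'\neq b$. Hence the pair $q,z'$ interlaces on $\partial\Omega_+$ with the pair $z_1,b$ or with the pair $z_2,b$. The corresponding paths must meet, a contradiction. \qed

\subsection{Proof of Theorem~\ref{thm:mirror}}
Suppose first that $\Omega$ is an oval. A local minimum point of $u|_\Sigma$, strict or not, would satisfy (i)--(iii). So there is none. Since $u$ vanishes at the endpoints of $\Sigma$, it increases from each endpoint to a single maximum point.

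In general, take approximating ovals $\Omega_n$. Let $u_n$ be their lowest odd eigenfunctions, normalized in $L^2$ and positive for $y>0$. The test function $y$ shows that the eigenvalues are bounded. By \eqref{eq:gaffney}, the $u_n$ are bounded in $H^2(\Omega_n)$ and hence uniformly H\"older continuous. A subsequence converges, uniformly and in $H^1(\Omega)$, to an odd Neumann eigenfunction of $\Omega$ that is nonnegative in $\Omega_+$. This limit is not orthogonal to $u$, so it is a positive multiple of $u$. Parametrize the boundaries by the polar angle about the midpoint of $L$. The boundary values then converge uniformly. Hence $u$ is nondecreasing along $\Sigma$ from each endpoint to some point $p\in\Sigma$.

Assume that $u$ is not a rectangular mode, and suppose that $u=c$ on an open arc of $\Sigma$. By Lemma~\ref{lem:rectangle}, this arc contains no segment. A convex curve has a second order Taylor expansion at almost every point, so some point $q$ of the arc satisfies (i). Near $q$ the function $(c-u)\one_\Omega$ lies in $H^2$ and has bounded Laplacian. It is therefore $C^1$, which gives (ii). Property (iii) is obvious, and we have contradicted Proposition~\ref{prop:nomin}. This proves part (1).

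Let $e$ be a normal at $p$. Both $u$ and $z\cdot e$ are nondecreasing along $\Sigma$ from each endpoint to $p$, so $\partial_eu\geq0$ on $\Sigma$. On $L$ we have $\partial_eu=e_yu_y\geq0$. Since $k^2<\lambda_1(\Omega_+)$, we may apply \eqref{eq:maxprinciple} in $\Omega_+$. Lemma~\ref{lem:rectangle} excludes $\partial_eu\equiv0$, and therefore
\[
\partial_eu>0\qquad\text{in }\Omega_+.
\]
This proves part (2). As $u\leq0$ for $y\leq0$, the maximum of $u$ is attained only at $p$. \qed

\end{document}
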